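# The 8/5 conjecture for branched flux patterns in type-I superconductors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Conti, Otto and Serfaty conjectured that, in a branched transport model for type-I superconductors, the magnetic flux through the surface of the sample is a measure of dimension 8/5. We prove this in a stronger form: the boundary flux of every minimizer is Ahlfors regular of dimension 8/5. We also show that every branch at depth $t$ carries flux of order $t^{8/7}$, and we obtain sharp energy bounds localized both horizontally and vertically. The proof works in every dimension and for every boundary penalization $H^{-s}$ with $1/4<s<1$.

## 1. Introduction

### The problem

Fix $d\ge1$, $s\in(0,1)$ and $\lambda,T>0$. Put $\mathbb T^d=(\mathbb R/\mathbb Z)^d$ and $p=1-1/d$. For $\nu=\sum_i\varphi_i\delta_{y_i}$ with distinct $y_i\in\mathbb T^d$ and $\varphi_i>0$, let
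$$P(\nu)=\sum_i\varphi_i^{p}.$$
Set $P(\nu)=\infty$ if the positive measure $\nu$ is not purely atomic. For a finite signed measure, let
$$\|\nu\|^2=\sum_{k\in\mathbb Z^d\setminus\{0\}}|k|^{-2s}|\hat\nu_k|^2 .$$
For a probability measure this is $\|\nu-1\|^2_{H^{-s}}$.

Consider weakly continuous curves $(\mu_z)_{|z|\le T}$ of probability measures on $\mathbb T^d$ that solve $\partial_z\mu+\nabla\cdot(v\mu)=0$. Their energy is
$$\mathcal E(\mu,v)=\int_{-T}^T\Big(P(\mu_z)+\int|v|^2\,d\mu_z\Big)dz+\lambda\|\mu_T\|^2+\lambda\|\mu_{-T}\|^2 .$$
The traces $\mu_{\pm T}$ are free. For the basic theory, including existence of minimizers, see [CGOS, DGR, CGK].

The physical case is $d=2$, $s=1/2$. With the constraint $\mu_{\pm T}=1$, the functional was derived from the Ginzburg–Landau energy in [CGOS]. The version with finite $\lambda$ is the reduced model proposed in [DGR] for the crossover to the non-uniform branching regime of [COS].

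**Conjecture** (Conti–Otto–Serfaty, stated in [DGR, §1.1]). *For $d=2$ and $s=1/2$, the traces of a minimizer have Hausdorff dimension $8/5$.*

Write $I(A,t)$ for the interior energy above a set $A\subset\mathbb T^d$, down to depth $t$:
$$I(A,t)=\int_{T-t}^T\int_A\big(\mu_z(\{y\})^{-1/d}+|v(z,y)|^2\big)\,d\mu_z(y)\,dz .$$

### Best previous results

* De Philippis, Goldman and Ruffini [DGR] proved in the physical case that $I(\mathbb T^2,t)\lesssim t^{1/3}$ and that the dimension lies in $[3/2,2]$. They showed that the bound $I(\mathbb T^2,t)\lesssim t^{3/7}$ would imply the conjecture.
* Cosenza, Goldman and Koser [CGK] studied $d=1$, where the conjectured dimension is $\frac43(1-s)$ for $s>1/4$. They proved this *assuming* that $\mu_T$ is Ahlfors regular. They also proved that $\mu_T$ has full dimension when $s\le1/4$.
* The latest advance I know of is a preprint of Cosenza, Goldman and Otto [CGO]. As I understand it, it gives the upper bound $8/5$ for a blown-up version of the physical model, again *assuming* local Ahlfors regularity. I have not consulted its full text, and nothing from it is used here.

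### New results

Define
$$\alpha=\frac{2d(d+1-2s)}{2d+1},\qquad \kappa=\frac{d+2s}{2d+1},\qquad \zeta=\frac1{2-\kappa},\qquad \beta=\kappa\zeta .$$
Then $0<\kappa<1$, and
$$\kappa=1-\frac{\alpha}{2d}=\alpha-d+2s,\qquad \beta=2\zeta-1=1-\frac{\alpha\zeta}{d}. \tag{1}$$
The conditions $s>1/4$, $\alpha<d$ and $\kappa<2s$ are equivalent.

Throughout, $c$ and $C$ denote positive constants depending only on $d,s,\lambda,T$. We write $X\asymp Y$ for $cY\le X\le CY$. Balls are closed balls of the torus.

**Theorem 1.** *Let $d\ge1$ and $1/4<s<1$. Every minimizer of $\mathcal E$ has the following properties, and likewise at $z=-T$.*

1. *For all $x\in\operatorname{spt}\mu_T$ and $0<r\le1$,*
$$\mu_T(B_r(x))\asymp r^\alpha .$$
*In particular, $\mu_T$ is comparable to $\mathcal H^\alpha$ restricted to $\operatorname{spt}\mu_T$. The measure and its support both have Hausdorff dimension $\alpha$.*
2. *For every $t\in(0,T]$, the measure $\mu_{T-t}$ consists of $\asymp t^{-\alpha\zeta}$ atoms, each of mass $\asymp t^{\alpha\zeta}$. For a.e. $t$ we have $|v(T-t,\cdot)|\le Ct^{\zeta-1}$ at these atoms.*
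3. *For every $t\in(0,T]$ we have $I(\mathbb T^d,t)\asymp t^\beta$. Moreover,*
$$I(B_\ell(x),t)\asymp\ell^\alpha t^\beta\qquad\text{for } x\in\operatorname{spt}\mu_T\text{ and } Ct^\zeta\le\ell\le1 .$$

In the physical case,
$$\alpha=\tfrac85,\qquad\zeta=\tfrac57,\qquad\alpha\zeta=\tfrac87,\qquad\beta=\tfrac37 .$$
So Theorem 1 proves the Conti–Otto–Serfaty conjecture. For $d=1$ it proves the conjecture of [CGK], together with the regularity assumed there.

Below the threshold $s=1/4$ we improve full dimension to bounded density.

**Theorem 2.** *Let $\mu$ be a minimizer. If $s<1/4$, then $\mu_T\le C\,dx$. If $s=1/4$, then $\mu_T(B_r(x))\le Cr^d\log(2/r)$ for all $x$ and $0<r\le1$.*

### Method

Our argument resembles in outline the scheme by which Ried and Román [RR] prove local energy bounds for branching in ferromagnets, following earlier work of Conti [C] and Viehmann [V]. They build a local competitor for a convex relaxation and make it admissible with a branching block. This gives a one-step improvement, which feeds a Campanato iteration. The height average of the field is controlled separately.

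In [RR] the boundary value is prescribed. Here it is the unknown, and its energy is nonlocal. Our relaxed competitor smooths part of the boundary measure; a global variation of this kind appears in [DGR]. The new step is to make the competitor admissible by attaching the branching block to a *randomly chosen* path of the minimizer. By concavity, this choice costs no perimeter on average away from the block. In the nonlocal energy it leaves only a quadratic error, which can be absorbed.

An iteration over scales gives the upper density bound (§4). That bound controls the averaged velocities, and a second iteration gives the lower density bound (§§5–6).

## 2. Preliminaries

### The perimeter

The functional $P$ is monotone, subadditive, $p$-homogeneous, translation invariant and weakly lower semicontinuous. A probability measure carried by $n$ points has $P\le n^{1/d}$.

Let $\nu^\omega$ be a random positive measure whose mean $\nu$ satisfies $P(\nu)<\infty$. Then $\nu^\omega$ is almost surely carried by the atoms of $\nu$. Jensen's inequality at each atom gives
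$$\mathbb E\,P(\nu^\omega)\le P(\nu). \tag{2}$$
If equality holds and $p>0$, then $\nu^\omega=\nu$ almost surely. If equality holds and $p=0$, then $\operatorname{spt}\nu^\omega=\operatorname{spt}\nu$ almost surely.

### Plans

From now on $t$ denotes depth below the surface. A *plan* is a probability measure $\eta$ on $C([0,T];\mathbb T^d)$ concentrated on $H^1$ paths. For any measure on paths, a subscript $t$ denotes its image under $\gamma\mapsto\gamma(t)$. Set
$$J(\eta)=\int_0^TP(\eta_t)\,dt+\int\!\!\int_0^T|\dot\gamma|^2\,dt\,d\eta,\qquad F(\eta)=J(\eta)+\lambda\|\eta_0\|^2 .$$
Lemma 4 below shows that $\inf F<\infty$.

**Lemma 1.** *If $(\mu,v)$ minimizes $\mathcal E$, there is a plan $\eta$ that minimizes $F$ among all plans and satisfies $\eta_t=\mu_{T-t}$ for all $t$. Moreover, $\dot\gamma(t)=-v(T-t,\gamma(t))$ almost everywhere.*

*Proof.* We use the superposition principle [AGS, Theorem 8.2.1], after embedding $\mathbb T^d$ isometrically in $\mathbb R^{2d}$. It states that a weakly continuous probability solution of the continuity equation with finite kinetic energy is the family of marginals of a probability measure on integral curves of $v$. Applied to the upper and lower halves of the sample, it gives plans $\eta,\eta^-$ with $F(\eta)+F(\eta^-)=\mathcal E(\mu,v)$.

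Conversely, let $\eta'$ be a plan with $F(\eta')<\infty$. The marginals of the paths $z\mapsto\gamma(T-|z|)$ solve the continuity equation, with the conditional mean of the velocity as vector field. By Jensen's inequality, their energy is at most $2F(\eta')$. Hence $F(\eta)+F(\eta^-)\le2\inf F$, and both plans are minimizers. ∎

Fix this plan $\eta$. Write $\sigma=\eta_0=\mu_T$ and $\theta(t,y)=\eta_t(\{y\})$. Note that competitors are unconstrained at depth $T$.

### Potentials

Let $H_a$ be the periodization of $g_a(x)=(\pi/a)^{d/2}e^{-\pi^2|x|^2/a}$. Its Fourier coefficients are $e^{-a|k|^2}$. For $a\ge1$ we have $|H_a-1|+|\nabla H_a|\le Ce^{-a}$. For $a\le1$ and $\nu\ge0$, summing over cubes of diameter $\sqrt a$ gives
$$H_a*\nu+\sqrt a\,|\nabla H_a*\nu|\le Ca^{-d/2}\sup_x\nu(B_{\sqrt a}(x)). \tag{3}$$

Let $c_s=1/\Gamma(s)$, so that $|k|^{-2s}=c_s\int_0^\infty e^{-a|k|^2}a^{s-1}da$. For $\nu\ge0$ define
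$$u_\nu=c_s\int_0^\infty\big(H_a*\nu-\nu(\mathbb T^d)\big)a^{s-1}\,da,\qquad u=u_\sigma .$$
These functions are bounded below. By Fubini's theorem, $\|\nu\|<\infty$ if and only if $\int_0^1\big(\int H_a*\nu\,d\nu\big)a^{s-1}da<\infty$. In particular, every measure $0\le\nu\le C\sigma$ has finite norm. For positive measures of finite norm, the associated scalar product is $\langle\nu,\nu'\rangle=\int u_\nu\,d\nu'$.

## 3. Consequences of minimality

### Reweighting

The next lemma uses the landscape function of branched transport [S, PSX].

**Lemma 2.** *Let $f\ge-1$ be a bounded Borel function on paths with $\int f\,d\eta=0$. Put*
$$G(f)=\frac1d\int_0^T\sum_y\theta(t,y)^p\,dt,$$
*where the sum runs over the atoms of $\eta_t$ that are not atoms of $((1+f)\eta)_t$. Then*
$$J((1+f)\eta)\le J(\eta)-2\lambda\int u\,d(f\eta)_0 \tag{4}$$
*and*
$$G(f)\le\lambda\|(f\eta)_0\|^2. \tag{5}$$

*Proof.* Define
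$$Z(\gamma)=\int_0^T\big(p\,\theta(t,\gamma(t))^{p-1}+|\dot\gamma|^2\big)dt .$$
This function is $\eta$-integrable because $J(\eta)<\infty$.

Reweighting multiplies the mass of an atom $y$ of $\eta_t$ by $1+b$, where $b$ is the mean of $f$ on $\{\gamma(t)=y\}$. If $b>-1$, we use $(1+b)^p\le1+pb$. If $b=-1$, the atom disappears, and we use $0=1+pb-1/d$. Summing over atoms and integrating in $t$ gives
$$J((1+f)\eta)\le J(\eta)+\int fZ\,d\eta-G(f). \tag{6}$$
By minimality,
$$0\le G(f)\le\int f\,\big(Z+2\lambda u(\gamma(0))\big)\,d\eta+\lambda\|(f\eta)_0\|^2 .$$
Apply this to $\pm\varepsilon f$ and let $\varepsilon\to0$. The linear term must vanish. This proves (5), and (4) follows from (6). ∎

### Tree structure

A *subtree at depth $t$* is a set of paths $S=\{\gamma:\gamma(t)=y\}$ with $\eta(S)>0$. The next lemma is a form of the known no-loop property [CGOS, DGR]. We prove the form we need.

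**Lemma 3.** *For every $t\in(0,T]$, the measure $\eta_t$ is purely atomic. If $0<\tau<t\le T$, each subtree at depth $\tau$ is contained, up to a null set, in a subtree at depth $t$.*

*Proof.* Take $\tau\in(0,T)$ with $P(\eta_\tau)<\infty$. Almost every $\tau$ has this property. Let $S_i$ be the subtrees at depth $\tau$, and choose independent random paths $\omega_i$ with laws $\eta(\,\cdot\,|S_i)$. On $[\tau,T]$, replace every path of $S_i$ by $\omega_i$.

The resulting plan $\eta^\omega$ has the same marginals as $\eta$ on $[0,\tau]$ and the same expected kinetic energy. Also $\mathbb E\eta_t^\omega=\eta_t$ for all $t$. Minimality therefore forces equality in (2) for a.e. $t>\tau$.

Suppose $p>0$. For a.e. $t>\tau$ and every continuous $g$, the sum $\sum_i\eta(S_i)g(\omega_i(t))$ has zero variance. By independence, each $\omega_i(t)$ is deterministic. By continuity, so is $\omega_i|_{[\tau,T]}$. This proves the inclusion for this $\tau$, and it gives $P(\eta_t)\le P(\eta_\tau)$ for all $t\ge\tau$. Hence $P(\eta_\tau)<\infty$ for every $\tau>0$, and the argument applies to every $\tau$.

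Suppose $p=0$. Fix a realization such that $\operatorname{spt}\eta_t=\{\omega_1(t),\dots,\omega_n(t)\}$ for a.e. $t>\tau$. By continuity, every $\gamma\in\operatorname{spt}\eta$ satisfies $\gamma(t)\in\{\omega_1(t),\dots,\omega_n(t)\}$ for all $t\ge\tau$. So again $P(\eta_t)<\infty$ for all $t>0$, and the argument applies to every $\tau$. The points $\omega_i(\tau)$ are distinct. Thus two paths of $\operatorname{spt}\eta$ that agree at $\tau$ agree on a right neighbourhood of $\tau$. Since this holds at every $\tau\in(0,T)$, continuity shows that they agree up to depth $T$. ∎

### Random grafting

We need a branching block, a Gaussian version of the usual dyadic construction [CGOS].

**Lemma 4.** *For $b>0$ and $0<\tau\le T$ there is a random path $\xi:[0,T]\to\mathbb R^d$ such that $\xi(0)$ has density $g_b$, $\xi=0$ on $[\tau,T]$, $\mathbb E\dot\xi=0$, and*
$$\int_0^\tau n(t)^{1/d}dt\le C\tau,\qquad\mathbb E\int_0^\tau|\dot\xi|^2dt\le Cb/\tau .$$
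*Here $n(t)$ is the number of possible values of $\xi(t)$.*

*Proof.* By scaling, it suffices to treat $b=\tau=1$. Let $Y$ have density $g_1$. Obtain $Y_j$ by rounding each coordinate of $Y$ toward zero to the set $2^{-j}\mathbb Z\cap[-j,j]$. Then $Y_0=0$, $\mathbb EY_j=0$ and $\mathbb E|Y-Y_j|^2\le C4^{-j}$. Also, $Y_j$ is a function of $Y_{j+1}$.

Set $\xi(3^{-j})=Y_j$, interpolate linearly, and put $\xi(0)=Y$. On $[3^{-j-1},3^{-j}]$ we have $n(t)^{1/d}\le C(j+1)2^j$. The two integrals are therefore bounded by $C\sum_j(j+1)(2/3)^j$ and $C\sum_j(3/4)^j$. ∎

For a Borel set $B$ with $\sigma(B)>0$, let $\eta^B=\eta(\,\cdot\,|\gamma(0)\in B)$ and $\sigma^B=\sigma|_B/\sigma(B)$. Define
$$D_B(b)=\int(u-H_b*u)\,d\sigma^B .$$
Up to a factor, this is the first-order gain in boundary energy from smoothing the flux in $B$ at scale $\sqrt b$.

**Lemma 5** (grafting inequality). *Let $\sigma(B)>0$, $0<\varphi\le\sigma(B')$, $b>0$ and $0<\tau\le T$. Then*
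$$2\lambda D_B(b)\le C\Big(\tau\varphi^{-1/d}+\frac b\tau\Big)+\lambda\varphi\int\|H_b(\cdot-x)-\sigma^{B'}\|^2\,d\sigma^B(x). \tag{7}$$

*Proof.* For a fixed path $\omega$, let $\pi^\omega$ be the law of $\omega+\xi$, with $\xi$ from Lemma 4. Draw $\omega$ with law $\eta^B$, and define
$$\eta^\omega=\eta-\varphi\eta^{B'}+\varphi\pi^\omega,\qquad\tilde\eta=\eta-\varphi\eta^{B'}+\varphi\eta^B .$$
These are plans, because $\varphi\eta^{B'}\le\eta$. We first compare their interior energies.

* For $t\ge\tau$ we have $\mathbb E\eta^\omega_t=\tilde\eta_t$, so (2) gives $\mathbb EP(\eta_t^\omega)\le P(\tilde\eta_t)$.
* For $t<\tau$, subadditivity and monotonicity give $P(\eta^\omega_t)\le P(\tilde\eta_t)+\varphi^pn(t)^{1/d}$.
* In the kinetic energy, the cross term between $\dot\omega$ and $\dot\xi$ vanishes because $\dot\xi$ has mean zero.

Hence $\mathbb EJ(\eta^\omega)\le J(\tilde\eta)+C(\tau\varphi^p+\varphi b/\tau)$. Applying (4) to $\tilde\eta$, we get
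$$\mathbb EJ(\eta^\omega)\le J(\eta)-2\lambda\varphi\int u\,d(\sigma^B-\sigma^{B'})+C(\tau\varphi^p+\varphi b/\tau).$$

The boundary measure is $\eta_0^\omega=\sigma+\varphi\big(H_b(\cdot-\omega(0))-\sigma^{B'}\big)$. Therefore
$$\mathbb E\|\eta_0^\omega\|^2=\|\sigma\|^2+2\varphi\Big(\int H_b*u\,d\sigma^B-\int u\,d\sigma^{B'}\Big)+\varphi^2\int\|H_b(\cdot-x)-\sigma^{B'}\|^2d\sigma^B(x).$$
Insert both formulas into $\mathbb EF(\eta^\omega)\ge F(\eta)$. The terms $\int u\,d\sigma^{B'}$ cancel, and division by $\varphi$ gives (7). ∎

## 4. The upper density bound

Fix a ball $B=B_r(x_0)$ with $r\le1$ and $m=\sigma(B)>0$. Write $D=D_B$ and
$$h(a)=\int H_a*\sigma\,d\sigma^B\ge0,\qquad W=\int_0^{r^2}h(a)a^{s-1}da .$$
Thus $W$ measures the part of the potential on $B$ that comes from scales below $r$. It is finite because $\|\sigma\|<\infty$. The next lemma does not use minimality.

**Lemma 6.** *For every $s\in(0,1)$ the following hold.*

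(a) $m\,r^{2s-d}\le CW$.

(b) $\displaystyle W\le Cr^{2s}+Cr^{2s}\int_{r^2}^\infty D(b)_+\,b^{-1-s}db$.

(c) *For all $b>0$, $D(b)\le c_s\int_0^bh(a)a^{s-1}da$. For $b\ge1$, $D(b)\le D(1)+C$.*

(d) *If $L\ge1$, $r^2\le b\le L^2r^2$ and $x\in B$, then $\|H_b(\cdot-x)-\sigma^B\|^2\le CL^2W/m$.*

*Proof.* (a) For $x,y\in B$ and $r^2/2\le a\le r^2$ we have $H_a(x-y)\ge cr^{-d}$. So $h(a)\ge cmr^{-d}$ on this range.

(b) The semigroup property gives
$$D(b)=c_s\int_0^\infty(h(a)-1)\big(a^{s-1}-(a-b)^{s-1}\mathbf 1_{a>b}\big)\,da. \tag{8}$$
We invert this as in Marchaud's formula for fractional derivatives [SKM]. Differentiating $((a-b)/b)^s$ in $b$ shows that, for $a>r^2$,
$$sr^{2s}\int_{r^2}^a(a-b)^{s-1}b^{-1-s}db=\frac{(a-r^2)^s}{a}.$$
Since $\int_0^\infty|h-1|a^{s-1}da<\infty$, Fubini's theorem applies and gives
$$sr^{2s}\int_{r^2}^\infty D(b)b^{-1-s}db=c_s\int_0^\infty(h(a)-1)\,\frac{a^s-(a-r^2)_+^s}{a}\,da .$$
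The weight on the right is nonnegative and equals $a^{s-1}$ on $(0,r^2)$. Its integral is $Cr^{2s}$, which is finite because $s<1$. As $h\ge0$, the right side is at least $c_sW-Cr^{2s}$.

(c) The weight in (8) has integral zero and is negative for $a>b$. Since $h\ge0$, the first claim follows. The second holds because $|H_b*u|\le C$ for $b\ge1$.

(d) Let $\nu=H_b(\cdot-x)-\sigma^B$. Then
$$|\hat\nu_k|\le(1-e^{-b|k|^2})+4\pi r|k|\le CLr|k| .$$
So the frequencies $0<|k|\le1/r$ contribute at most $CL^2r^{2s-d}$ to $\|\nu\|^2$.

For $|k|>1/r$ we treat the two parts of $\nu$ separately. The Gaussian contributes at most $r^{2s}\sum_ke^{-2r^2|k|^2}\le Cr^{2s-d}$. For these $k$ we also have $|k|^{-2s}\le C\int_0^{r^2}e^{-a|k|^2}a^{s-1}da$. Since $\sigma^B\le\sigma/m$, it follows that
$$\sum_{|k|>1/r}|k|^{-2s}\big|\widehat{\sigma^B}_k\big|^2\le C\int_0^{r^2}\Big(\int H_a*\sigma^B\,d\sigma^B\Big)a^{s-1}da\le \frac{CW}m .$$
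Finally, $r^{2s-d}\le CW/m$ by (a). ∎

**Until the proof of Theorem 2, assume $s>1/4$.** Set
$$\Phi(r)=r^{-\alpha}\sup_x\sigma(B_r(x)),\qquad M(r)=\sup_{\rho\ge r}\Phi(\rho).$$
The function $M$ is nonincreasing, and $M(r)\le r^{-\alpha}<\infty$. For $r\le1$ we have $M(r)\ge\Phi(\sqrt d)=d^{-\alpha/2}$.

**Proposition 7** (one-step improvement). *For every $r>0$,*
$$\Phi(r)\le\tfrac12M(r)+C .$$

*Proof.* Let $L\ge1$ be a large number, fixed at the end. In this proof, only the constants written $C_L$ depend on $L$. If $r>1$, then $\Phi(r)\le1$. So consider a ball $B$ of radius $r\le1$. We may assume $m=\sigma(B)\ge r^\alpha$. Write $M=M(r)$.

*Nearby scales.* Let $r^2\le b\le L^2r^2$. Apply (7) with
$$B'=B,\qquad\varphi=L^{-3}m,\qquad\tau=Tr^{2-\kappa}.$$
By (1) and $m\ge r^\alpha$, both $\tau\varphi^{-1/d}$ and $b/\tau$ are at most $C_Lr^\kappa$. Lemma 6(d) then gives
$$D(b)\le C_Lr^\kappa+CL^{-1}W. \tag{9}$$

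*Large scales.* By (3), $h(a)\le CMa^{(\alpha-d)/2}$ for $r^2\le a\le1$. Using Lemma 6(c), (1) and $M\ge c$, we get
$$D(b)\le CW+CMb^{\kappa/2}\qquad\text{for all }b\ge r^2. \tag{10}$$

*Conclusion.* In Lemma 6(b), use (9) for $b\le L^2r^2$ and (10) for $b>L^2r^2$. The integral converges because $\kappa<2s$. Since also $r^{2s}\le r^\kappa$, we obtain
$$W\le C_Lr^\kappa+C(L^{-1}+L^{-2s})W+CL^{\kappa-2s}Mr^\kappa .$$
For large $L$, the second term is absorbed into the left side. Lemma 6(a) and (1) then give
$$mr^{-\alpha}\le C_L+CL^{\kappa-2s}M .$$
Fix $L$ so large that also $CL^{\kappa-2s}\le1/2$. ∎

Apply the proposition at every $\rho\ge r$ and take the supremum. This gives $M(r)\le\frac12M(r)+C$. Since $M(r)$ is finite, we conclude that
$$\sigma(B_r(x))\le Cr^\alpha\qquad\text{for all }x\text{ and all }r>0. \tag{11}$$

**Corollary 8.** *If $0\le\nu\le\sigma$, then $u_\nu$ is finite and $|u_\nu(x)-u_\nu(y)|\le C\operatorname{dist}(x,y)^\kappa$.*

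*Proof.* By (3) and (11), $H_a*\nu\le Ca^{(\alpha-d)/2}$ for $a\le1$. So $u_\nu$ is finite, as $\kappa>0$. With $\ell=\operatorname{dist}(x,y)$, the same estimates bound the difference by
$$C\int_0^1a^{\kappa/2-1}\min(1,\ell a^{-1/2})\,da+C\ell .$$
This is at most $C\ell^\kappa$, because $0<\kappa<1$. ∎

## 5. Velocity and flux of the branches

**Proposition 9.** *We have $|\dot\gamma(t)|\le Ct^{\zeta-1}$ for $\eta\otimes dt$-almost every $(\gamma,t)$. Consequently there is a constant $C_1$ such that, for $\eta$-a.e. $\gamma$,*
$$\operatorname{dist}(\gamma(t),\gamma(0))\le C_1t^\zeta\qquad\text{for all }t\in[0,T]. \tag{12}$$

*Proof.* Let $S$ be a subtree at depth $t$. Put $m=\eta(S)$ and $\nu=(\eta|_S)_0$. Define its mean velocity and the height average of that velocity:
$$V(\tau)=\frac1m\int_S\dot\gamma(\tau)\,d\eta,\qquad\bar V=\frac1t\int_0^tV(\tau)\,d\tau .$$
Let $w\in H^1([0,T];\mathbb R^d)$ vanish on $[t,T]$. Replace each $\gamma\in S$ by $\gamma+w$.

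By Lemma 3, $(\eta|_S)_\tau$ and $(\eta|_{S^c})_\tau$ have no common atom for $0<\tau\le t$. So the perimeter does not increase. The norm of $\nu$ is translation invariant. Hence, by Corollary 8, the squared norm of the boundary measure changes by
$$2\int\big(u_{\sigma-\nu}(x+w(0))-u_{\sigma-\nu}(x)\big)\,d\nu(x)\le Cm|w(0)|^\kappa .$$
Minimality now gives
$$0\le\int_0^t\big(2V\cdot\dot w+|\dot w|^2\big)\,d\tau+C|w(0)|^\kappa .$$

First choose $\dot w=\bar V-V$ on $(0,t)$. Then $w(0)=0$, and we get $V=\bar V$ a.e. on $(0,t)$. Next choose $\dot w=-\bar V$. This gives $t|\bar V|^2\le C(t|\bar V|)^\kappa$, that is, $t|\bar V|\le Ct^\zeta$. Thus
$$|V(\tau)|\le Ct^{\zeta-1}\qquad\text{for a.e. }\tau\in(0,t). \tag{13}$$

It remains to pass from subtrees to single paths. There are countably many subtrees at rational depths. So for a.e. $\tau\in(0,T)$, the bound (13) holds for all subtrees at all rational depths $t>\tau$. Also, for a.e. $\tau$, the derivative $\dot\gamma(\tau)$ exists $\eta$-a.e. and lies in $L^2(\eta)$. Fix such a $\tau$ and rationals $t_n\downarrow\tau$.

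Let $\mathcal F_n$ be the completed $\sigma$-algebra generated by $\gamma(t_n)$. By Lemma 3 these increase with $n$. By (13),
$$\big|\mathbb E_\eta[\dot\gamma(\tau)\,|\,\mathcal F_n]\big|\le Ct_n^{\zeta-1}.$$
The derivative $\dot\gamma(\tau)$ is determined by the sequence $(\gamma(t_n))_n$. By the martingale convergence theorem, it is the almost sure limit of these conditional expectations. This proves the velocity bound, and (12) follows by integration. ∎

**Proposition 10.** *Every subtree $S$ at depth $t\in(0,T]$ satisfies $\eta(S)\asymp t^{\alpha\zeta}$.*

*Proof.* Let $S=\{\gamma(t)=y\}$ and $m=\eta(S)$. By (12) and (11),
$$m\le\sigma(B_{C_1t^\zeta}(y))\le Ct^{\alpha\zeta}.$$
For the lower bound, we compare with the plan in which $S$ is removed.

*Step 1: removing a subtree.* Suppose that $S'$ is a set of paths disjoint from $S$, with $\eta(S')\ge m$. Suppose also that almost all paths of $S\cup S'$ start in a set of diameter at most $\ell$. We claim that
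$$m\ge c\,(t\ell^{-\kappa})^d. \tag{14}$$

Apply (5) with $f=-\mathbf 1_S+\frac m{\eta(S')}\mathbf 1_{S'}$. By Lemma 3, all atoms of $(\eta|_S)_\tau$ disappear for $0<\tau\le t$. Hence $G(f)\ge tm^p/d$.

On the other hand, $(f\eta)_0=\nu'-\nu$, where $0\le\nu,\nu'\le\sigma$. Both measures have mass $m$ and are carried by the same set of diameter at most $\ell$. Corollary 8 gives
$$\|\nu'-\nu\|^2=\int(u_{\nu'}-u_\nu)\,d(\nu'-\nu)\le Cm\ell^\kappa .$$
So $tm^p\le Cm\ell^\kappa$, which is (14).

*Step 2: iteration in depth.* Let $q=2^{1/(\alpha\zeta)}$. Let $\psi(t)$ be the infimum of $t^{-\alpha\zeta}\eta(S)$ over all subtrees at depth $t$.

Suppose $T/q<t\le T$. Either $m>1/2$, or (14) applies with $S'=S^c$ and $\ell=\sqrt d$. Thus $\psi\ge c_0>0$ on $(T/q,T]$.

Suppose $t\le T/q$, and let $\hat S$ be the subtree at depth $qt$ that contains $S$. There are two cases.

* If $\eta(\hat S)\ge2m$, use (14) with $S'=\hat S\setminus S$ and $\ell=2C_1(qt)^\zeta$. By (1), this gives $m\ge c_1t^{d(1-\beta)}=c_1t^{\alpha\zeta}$.
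* If $\eta(\hat S)<2m$, then $m>\frac12\psi(qt)(qt)^{\alpha\zeta}=\psi(qt)\,t^{\alpha\zeta}$.

Hence $\psi(t)\ge\min(c_1,\psi(qt))$. By induction, $\psi\ge\min(c_0,c_1)$ on $(0,T]$. ∎

## 6. Proofs of the theorems

**Proof of Theorem 1.** Part 2 follows from Lemmas 1 and 3 and Propositions 9 and 10.

The upper bound in part 1 is (11). For the lower bound, let $x\in\operatorname{spt}\sigma$ and $0<r\le1$. Put
$$t=\min\big(T,(r/(4C_1))^{1/\zeta}\big).$$
The paths starting in $B_{r/2}(x)$ have positive measure. So a positive measure of them lie in one subtree $S=\{\gamma(t)=y\}$. By (12), $y\in B_{3r/4}(x)$. By (12) again, almost all paths of $S$ start in $B_r(x)$. Proposition 10 gives
$$\sigma(B_r(x))\ge\eta(S)\ge ct^{\alpha\zeta}\ge cr^\alpha .$$
The statements about Hausdorff measure and dimension are the standard consequences of these two density bounds.

For part 3, the identities (1) and part 2 show that the integrand of $I$ at depth $\tau$ is $\asymp\tau^{\beta-1}$. Therefore
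$$I(A,t)\asymp\int_0^t\tau^{\beta-1}\eta_\tau(A)\,d\tau .$$
For $A=\mathbb T^d$ this is $\asymp t^\beta$. If $\ell\ge2C_1t^\zeta$ and $\tau\le t$, then (12) gives
$$\sigma(B_{\ell/2}(x))\le\eta_\tau(B_\ell(x))\le\sigma(B_{2\ell}(x)).$$
For $x\in\operatorname{spt}\sigma$ and $\ell\le1$, both outer terms are $\asymp\ell^\alpha$. This proves the localized bound. ∎

**Proof of Theorem 2.** Lemmas 1–6 hold for every $s\in(0,1)$. Let $B$ be a ball of radius $r\le1$ with $\sigma(B)>0$. For $b\le1$, apply (7) with
$$B'=\mathbb T^d,\qquad\varphi=b^{\alpha/2},\qquad\tau=Tb^{1-\kappa/2}.$$
Since $s\le1/4<d/2$, we have $\|H_b\|^2\le Cb^{s-d/2}$. Also $\|\sigma\|^2\le\lambda^{-1}\min F\le C$. By (1), it follows that $D(b)\le Cb^{\kappa/2}$ for $b\le1$. Lemma 6(c) gives $D(b)\le C$ for $b\ge1$. Parts (a) and (b) of Lemma 6 now yield
$$\sigma(B)\le Cr^d\Big(1+\int_{r^2}^1b^{\kappa/2-s-1}\,db\Big).$$
If $s<1/4$, then $\kappa>2s$ and the integral is bounded. So $\sigma(B_r(x))\le Cr^d$ for all balls, which means $\sigma\le C\,dx$. If $s=1/4$, then $\kappa=2s$ and the integral equals $2\log(1/r)$. ∎
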